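# The relative Dixmier theorem for C\*-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the unital inclusions $A\subseteq B$ of C\*-algebras that have Popa's relative Dixmier property. No assumption of separability, nuclearity, finite index or existence of a conditional expectation is made. If $A$ is simple and has no tracial state, the property is equivalent to uniqueness of the pseudo-expectation. If $A$ is simple with unique tracial state $\tau$, it is equivalent to uniqueness of the completely positive extension of $\pi_\tau$ with values in the injective envelope of $\pi_\tau(A)''$. We deduce a characterization of the strong averaging property for automorphisms of arbitrary unital C\*-algebras, and we answer the three questions in Rørdam's paper on that property. The method also shows that a unital C\*-algebra is strongly amenable in Johnson's sense exactly when it is nuclear and every nonzero quotient has a tracial state.

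## 1. Introduction

All C\*-algebras and inclusions are unital, and "ucp" means unital completely positive. For $A\subseteq B$ and $x\in B$, let
$$C_A(x)=\overline{\operatorname{conv}}\{u^*xu:u\in U(A)\}\qquad\text{(norm closure)}.$$
The inclusion has the *relative Dixmier property* if $C_A(x)$ contains a scalar for every $x\in B$. As in [R1], $A$ has the *Dixmier property* if $A\subseteq A$ has the relative one.

### Previous results

The case $B=A$ is completely understood. Haagerup and Zsidó [HZ] proved that a simple C\*-algebra has the Dixmier property if and only if it has at most one tracial state. Archbold, Robert and Tikuisis [ART] settled the non-simple case. For proper inclusions, the known results concern special classes.

* For abelian $A$, averaging into $A$ is governed by unique extension of pure states [An, ABG].
* Popa [Po1] proved that finite-index inclusions of von Neumann algebras admit averaging into the relative commutant. An inclusion of II$_1$ factors with separable preduals has the relative Dixmier property exactly when it is irreducible and of finite index ([Po1]; see also [R2]). In [Po2] Popa gave sufficient conditions for finite-index C\*-inclusions and for crossed products.
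* Bédos and Omland [BO] treated certain inclusions of twisted group algebras arising from normal subgroups.
* Rørdam [R1] showed that $A\subseteq A\rtimes_r\Gamma$ has the property if and only if $A$ has the Dixmier property and each $\alpha_t$, $t\ne e$, has the *strong averaging property*. For an automorphism $\alpha$, this means that $0\in\overline{\operatorname{conv}}\{vb\alpha(v)^*:v\in U(A)\}$ for all $b\in A$. He found a necessary condition for it and, for separable $A$, a stronger sufficient condition. He closed the gap for commutative algebras, and for separable algebras that are simple or have stable rank one.

I know of no earlier criterion for general inclusions.

### New results

Write $I(Q)$ for Hamana's injective envelope of a C\*-algebra $Q$.

**Definition.** A *test* for $A$ is a homomorphism $\pi:A\to Q$ of one of two kinds:

* the quotient map onto $Q=A/M$, for a maximal ideal $M$;
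* the GNS map into $Q=\pi_\tau(A)''$, for an extreme tracial state $\tau$.

Given $A\subseteq B$, a *$\pi$-expectation* is a ucp map $B\to I(Q)$ extending $\pi$.

Such maps exist by injectivity. For simple $A$ and $\pi=\mathrm{id}$, they are the *pseudo-expectations* of Pitts (see [PZ]).

**Theorem A.** *For any inclusion $A\subseteq B$, the following are equivalent.*

1. *$\operatorname{dist}(C_A(x),A)=0$ for every $x\in B$.*
2. *For every test $\pi$ for $A$, there is exactly one $\pi$-expectation.*

*The inclusion has the relative Dixmier property if and only if $A$ has the Dixmier property and (2) holds.*

Corollary 5.2 is the corresponding result for averaging into $A'\cap B$. For simple $A$ we obtain the relative form of the Haagerup–Zsidó theorem. A state $\psi$ on $B$ is *$A$-central* if $\psi(ax)=\psi(xa)$ for $a\in A$ and $x\in B$.

**Theorem B.** *Let $A\subseteq B$ with $A$ simple. The inclusion has the relative Dixmier property if and only if one of the following holds.*

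1. *$A$ has no tracial state, and there is exactly one pseudo-expectation $B\to I(A)$.*
2. *$A$ has exactly one tracial state $\tau$, and $\pi_\tau$ has exactly one ucp extension $B\to I(\pi_\tau(A)'')$.*

*If $\pi_\tau(A)''$ is injective, for instance if $A$ is nuclear, the extension condition in (2) says that $B$ has exactly one $A$-central state.*

The next theorem answers [R1, Question 2.24] affirmatively; a negative answer was suspected there. An automorphism is *residually outer* if it induces an outer automorphism on the quotient by each proper invariant ideal. An automorphism of a von Neumann algebra is *properly outer* if it is outer on each nonzero invariant central summand.

**Theorem C.** *For an automorphism $\alpha$ of a unital C\*-algebra $A$, the following are equivalent.*

1. *$\alpha$ has the strong averaging property.*
2. *$\alpha$ is residually outer, and its extension to the finite part of $A^{**}$ is properly outer.*
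3. *$\alpha$ is outer on $A/M$ for every invariant maximal ideal $M$, and on $\pi_\tau(A)''$ for every extreme tracial state $\tau$ that is invariant.*

An *approximate diagonal* for $A$ is a bounded net $(\Delta)$ in the projective tensor product $A\hat\otimes A$ such that $m(\Delta)\to1$ and $a\Delta-\Delta a\to0$ for all $a\in A$. Here $m$ is multiplication, $a(c\otimes d)=ac\otimes d$ and $(c\otimes d)a=c\otimes da$. The algebra is *symmetrically amenable* if the $\Delta$ can be chosen flip-invariant. It is *strongly amenable*, a notion going back to Johnson [Jo], if they can be chosen in $\operatorname{conv}\{u\otimes u^*:u\in U(A)\}$.

Ozawa [Oz1] characterized symmetric amenability and left open whether it implies strong amenability. This implication is part of a conjecture of Alekseev, Schmidt and Thom [AST], who verified the conjecture for a class of classifiable algebras; see also [Oz2].

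**Theorem D.** *A unital C\*-algebra is strongly amenable if and only if it is nuclear and every nonzero quotient has a tracial state. Thus strong and symmetric amenability coincide.*

Section 7 answers Rørdam's other two questions [R1, Questions 2.5 and 3.6] negatively. It also shows that a faithful unique pseudo-expectation implies neither aperiodicity nor norming. Both relationships are listed as open in [Za].

### Method

Hahn–Banach separation naturally produces averages $\sum a_i^*xa_i$ with $\sum a_i^*a_i=1$. It is used in this spirit for generalized Powers averaging in [AU, GP]. The difficulty is to replace the $a_i$ by multiples of unitaries. For properly infinite von Neumann algebras this can be done in the weak topology [Zh, Theorem F]. In the presence of traces there is a real obstruction [R1, Example 2.22].

We show that it is enough to arrange $\sum a_ia_i^*\approx1$ as well (Section 2). We then show that every obstruction to this second normalization comes from a tracial test (Section 4).

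## 2. Producing unitary averages

Banach $A$-bimodules are assumed unital, with $\|axb\|\le\|a\|\|x\|\|b\|$. The set $C_A(x)$ makes sense in any such bimodule $X$. A *mixing map* is a convex combination of maps $x\mapsto u^*xu$ with $u\in U(A)$. Mixing maps are contractions and are closed under composition. We call $X$ *averageable* if $0\in C_A(x)$ for all $x\in X$.

The following lemma adapts a fact known for matrix algebras: double commutators generate semigroups of unitary averages [KuM].

**Lemma 2.1.** *For $x\in X$ and self-adjoint $h_1,\dots,h_n\in A$,*
$$\operatorname{dist}(0,C_A(x))\le\Big\|\sum_j h_jxh_j\Big\|+\Big\|1-\sum_jh_j^2\Big\|\,\|x\|.$$

*Proof.* Put $Dy=\frac12\sum_j[h_j,[h_j,y]]$ and $d=\sum_jh_j^2$. Then
$$x-Dx=\sum_jh_jxh_j+\tfrac12\big((1-d)x+x(1-d)\big),$$
so it suffices to bound the distance by $\|x-Dx\|$. The mixing maps
$$T_sy=\frac1{2n}\sum_j\big(e^{ish_j}ye^{-ish_j}+e^{-ish_j}ye^{ish_j}\big)$$
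satisfy $T_s=1-\frac{s^2}{n}D+O(s^4)$ in operator norm. Given $\varepsilon>0$, fix $s>0$ so small that $y=ns^{-2}x$ satisfies $\|Dx-(1-T_s)y\|<\varepsilon$. By telescoping,
$$\Big\|\frac1m\sum_{l=0}^{m-1}T_s^lx\Big\|\le\|x-Dx\|+\varepsilon+\frac{2\|y\|}m .$$
Let $m\to\infty$, and then $\varepsilon\to0$. ∎

**Proof of Theorem D.** By [Oz1, Theorem 2], the following are equivalent:

* (i) $A$ is nuclear and every nonzero quotient has a tracial state;
* (ii) $A$ has an approximate diagonal of finite sums $\sum c_i^*\otimes c_i$ with $\sum c_i^*c_i=1$, $\sum\|c_i\|^2\to1$ and $\sum c_ic_i^*\to1$;
* (iii) $A$ is symmetrically amenable;
* (iv) $A$ has an approximate diagonal of flip-invariant finite sums $\sum c_i^*\otimes c_i$ with $\sum\|c_i\|^2\le1$.

Strong amenability clearly gives (ii). Conversely, take $(\Delta)$ as in (iv). If $c=h+ik$ with $h,k$ self-adjoint, then
$$\tfrac12(c^*\otimes c+c\otimes c^*)=h\otimes h+k\otimes k.\tag{2.1}$$
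By flip-invariance, each $\Delta$ therefore has the form $\sum h_j\otimes h_j$ with $h_j=h_j^*$.

Give $A\hat\otimes A$ the bimodule structure $b\cdot(c\otimes d)\cdot b'=cb'\otimes bd$. For finite $F\subseteq A$, let $X$ be the $\ell^\infty$-sum of copies of this bimodule indexed by $F$, and put $x=(a\otimes1-1\otimes a)_{a\in F}$. Then
$$b\cdot x\cdot b'=\big(a(b'\otimes b)-(b'\otimes b)a\big)_{a\in F}.$$
Along the net, $\sum h_j\cdot x\cdot h_j=(a\Delta-\Delta a)_{a\in F}\to0$ and $\sum h_j^2=m(\Delta)\to1$. Lemma 2.1 gives $0\in C_A(x)$. Hence, for each $\varepsilon>0$, some $\Delta'\in\operatorname{conv}\{u\otimes u^*\}$ satisfies $\|a\Delta'-\Delta'a\|<\varepsilon$ for all $a\in F$. Since $m(\Delta')=1$ and $\|\Delta'\|\le1$, the algebra is strongly amenable. ∎

Now let $A\subseteq B$. A finite list $a_1,\dots,a_n\in A$ defines completely positive maps on $B$,
$$\theta(x)=\sum_ia_i^*xa_i,\qquad\theta^\dagger(x)=\sum_ia_ixa_i^*.$$
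We call $\theta$ an *$A$-inner map*, and regard the list as part of its data.

**Lemma 2.2.** *Let $x\in B$. If there are $A$-inner maps with $\theta_n(1)\to1$, $\theta_n^\dagger(1)\to1$ and $\theta_n(x)\to0$, then $0\in C_A(x)$.*

*Proof.* For an $A$-inner map $\theta$, we have $\theta^\dagger\theta(y)=\sum_{i,j}c_{ij}^*yc_{ij}$ with $c_{ij}=a_ia_j^*$. Since $c_{ij}^*=c_{ji}$, identity (2.1) shows that $\theta^\dagger\theta$ has the form $y\mapsto\sum h_lyh_l$ with self-adjoint $h_l\in A$. As $\|\theta_n^\dagger\|=\|\theta_n^\dagger(1)\|$, we have $\theta_n^\dagger\theta_n(1)\to1$ and $\theta_n^\dagger\theta_n(x)\to0$. Apply Lemma 2.1. ∎

## 3. Maps into injective envelopes

We use the following standard facts [Ha; Pa, Chapter 15]. The envelope $I(Q)$ is an injective C\*-algebra containing $Q$. It is *rigid*: the only ucp self-map fixing $Q$ is the identity. It is *essential*: a ucp map on $I(Q)$ that is completely isometric on $Q$ is completely isometric. Also, a ucp extension of a \*-homomorphism is a bimodule map for that homomorphism.

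For each test $\pi:A\to Q$, the algebra $Q$ is simple, since finite factors are simple. We regard $I(Q)$ as an $A$-bimodule through $\pi$. Fix a faithful unital representation $Q\subseteq B(H)$, taking $H=L^2(A,\tau)$ for a tracial test. By injectivity, $\mathrm{id}_Q$ extends to ucp maps
$$j:I(Q)\to B(H),\qquad P:B(H)\to I(Q).$$
Both are $Q$-bimodule maps, and $Pj=\mathrm{id}$ by rigidity.

**Lemma 3.1.** *Let $A\subseteq B$ and $x=x^*\in B$. At least one of the following holds.*

* (a) *$\theta(x)\le-\delta$ for some unital $A$-inner map $\theta$ and some $\delta>0$.*
* (b) *$\Psi(x)\ge0$ for some test $\pi:A\to A/M$ and some $\pi$-expectation $\Psi$.*

*Proof.* The elements $\theta(x)$, with $\theta$ any $A$-inner map, form a convex cone. Suppose that it contains a negative invertible element $\theta(x)$. Since $\|x\|\theta(1)\ge-\theta(x)$, the element $\theta(1)$ is invertible. Replacing each $a_i$ by $a_i\theta(1)^{-1/2}$ gives (a).

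Otherwise, separate this cone from the open cone of negative invertible elements. We obtain a state $\varphi$ on $B$ with $\varphi(a^*xa)\ge0$ for all $a\in A$. Let $(\rho,\xi)$ be its GNS representation, and let $\Phi$ be the compression of $\rho$ to $K=\overline{\rho(A)\xi}$. Then $\Phi$ is ucp, $\Phi(x)\ge0$, and $\sigma=\Phi|_A$ is a representation.

Choose a maximal ideal $M\supseteq\ker\sigma$. Extend the quotient map $\sigma(A)\to A/M$ to a ucp map $B(K)\to I(A/M)$. Its composition with $\Phi$ gives (b). ∎

**Lemma 3.2.** *Let $A\subseteq B$, and let $\pi:A\to Q$ be a test.*

* (a) *If $y\in I(Q)$ is self-adjoint and $y\not\le0$, then $\theta(y)\ge\delta$ for some unital $Q$-inner map $\theta$ and some $\delta>0$.*
* (b) *$\pi(A)'\cap I(Q)=\mathbb C$. Hence every completely positive $A$-bimodule map $B\to I(Q)$ is a nonnegative multiple of a $\pi$-expectation.*
* (c) *Every completely bounded $A$-bimodule map $\Phi:B\to I(Q)$ is a linear combination of $\pi$-expectations.*

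*Proof.* (a) Apply Lemma 3.1 to $Q\subseteq I(Q)$ and $-y$. By simplicity and rigidity, the only possible $\Psi$ there is the identity.

(b) Let $y=y^*$ commute with $\pi(A)$. Then $j(y)$ commutes with $\pi(A)''\supseteq Q$, so $y=Pj(y)$ commutes with $Q$. Thus $y$ is fixed by unital $Q$-inner maps. By (a), $y\ge t$ whenever $t<\max\operatorname{sp}(y)$, so $y$ is scalar. For the second assertion, a bimodule map sends $1$ into $\pi(A)'\cap I(Q)$.

(c) This is a form of Wittstock's decomposition theorem. Write $j\Phi(b)=V^*\rho(b)W$ with $\rho$ a unital representation of $B$ [Pa, Theorem 8.4]. The right module property gives
$$V^*\rho(b)\big(\rho(a)W-W\pi(a)\big)=0\qquad(a\in A,\ b\in B).$$
Let $e\in\rho(B)'$ be the projection onto the closed span of $\rho(B)VH$. Replacing $W$ by $eW$ leaves $j\Phi$ unchanged and gives $\rho(a)W=W\pi(a)$. By the same argument we can then arrange $\rho(a)V=V\pi(a)$.

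By polarization, $j\Phi$ is a linear combination of the completely positive bimodule maps $R^*\rho(\cdot)R$, where $R=W+i^lV$ and $0\le l\le3$. Apply $P$ and use (b). ∎

## 4. The averaging theorem for bimodules

An *operator $A$-bimodule* is, up to completely isometric bimodule isomorphism, a closed subspace $X$ of a C\*-algebra $B\supseteq A$ with $AXA\subseteq X$. By the Christensen–Effros–Sinclair representation theorem [BLM, Theorem 3.3.1], the quotient of an operator bimodule by a closed sub-bimodule is again an operator bimodule.

**Theorem 4.1.** *An operator $A$-bimodule $X$ is averageable if and only if, for every test $\pi:A\to Q$, the only completely bounded $A$-bimodule map $X\to I(Q)$ is zero.*

As in [Oz1, R1], we split the bidual. Regard $A^{**}$ as a subalgebra of $B^{**}$, and extend functionals normally. Let $z$ be the central projection of $A^{**}$ such that $zA^{**}$ is finite and $(1-z)A^{**}$ is properly infinite or zero. Note that $z$ need not commute with $B$.

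**Lemma 4.2.** *Let $x\in B$. Suppose that $\inf\|\theta(x)\|=0$, the infimum being over unital $A$-inner maps, but that $0\notin C_A(x)$. Then there are hermitian $f,g\in A^*$ and a functional $\varphi\in B^*$ such that*
$$f(a^*a)+g(aa^*)\le\operatorname{Re}\varphi(a^*xa)\qquad(a\in A^{**})\tag{4.1}$$
*and $f(z)+g(z)>0$. In particular, $A$ has a tracial state.*

*Proof.* The triples $(\theta(1),\theta^\dagger(1),\theta(x))$ form a convex cone in $A_{sa}\oplus A_{sa}\oplus B$. By Lemma 2.2, its closure does not contain $(1,1,0)$. Separation gives $f,g,\varphi$ satisfying (4.1) for $a\in A$, with $f(1)+g(1)>0$. Kaplansky's density theorem extends (4.1) to $A^{**}$.

It remains to show that $f(e)\le0$ and $g(e)\le0$, where $e=1-z$. Choose $s_n\in eA^{**}$ with $s_n^*s_n=e$ and pairwise orthogonal range projections $p_n$. Then $p_n\to0$ strongly.

Taking $a=s_n^*$ in (4.1) gives
$$f(p_n)+g(e)\le\operatorname{Re}\varphi(s_nxs_n^*).$$
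The bounded sequence $s_nxs_n^*\in p_nB^{**}p_n$ tends to $0$ ultraweakly. Hence $g(e)\le0$.

Next let $\theta$ be a unital $A$-inner map with coefficients $a_i$. Taking $a=a_is_n$ and summing over $i$ gives
$$f(e)+g(\theta^\dagger(p_n))\le\operatorname{Re}\varphi(s_n^*\theta(x)s_n)\le\|\varphi\|\|\theta(x)\|.$$
Let $n\to\infty$, and then take the infimum over $\theta$. This gives $f(e)\le0$. ∎

**Proof of Theorem 4.1, sufficiency.** Suppose that all the bimodule maps in the statement vanish, and realize $X$ inside some $B\supseteq A$. Then $X$ lies in the common kernel $X_0\subseteq B$ of all $\pi$-expectations, for all tests $\pi$. This is a closed self-adjoint sub-bimodule, and we show that it is averageable.

We can average real and imaginary parts successively, so it suffices to treat $x=x^*\in X_0$. Suppose for a contradiction that $0\notin C_A(x)$.

*Step 1: the simple quotients.* Let $\varepsilon>0$. Every $\pi$-expectation sends $x-\varepsilon$ to $-\varepsilon$. By Lemma 3.1, there is a unital $A$-inner map $\theta_1$ with $\theta_1(x)\le\varepsilon$. The same argument, applied to $-\theta_1(x)\in X_0$, gives a unital $A$-inner map $\theta_2$ with $\theta_2\theta_1(x)\ge-\varepsilon$. Thus $\|\theta_2\theta_1(x)\|\le\varepsilon$.

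Lemma 4.2 now provides $f,g,\varphi$. Since $x=x^*$, we may take $\varphi$ hermitian. Write $\varphi=\varphi_+-\varphi_-$ with $\varphi_\pm\ge0$.

*Step 2: producing a trace.* Let $\operatorname{ctr}$ be the centre-valued trace of $zA^{**}$. By Dixmier's approximation theorem, there is a net $(T_\lambda)$ of convex combinations of maps $y\mapsto u^*yu$, with $u\in U(zA^{**})$, such that $T_\lambda(a)\to\operatorname{ctr}(za)$ in norm for all $a\in A$.

These maps are positive contractions on $B^{**}$. After passing to a subnet, $\varphi_\pm\circ T_\lambda|_B$ converge weak\* to positive functionals $\psi_\pm$ on $B$. Their restrictions to $A$ are the tracial functionals $a\mapsto\varphi_\pm(\operatorname{ctr}(za))$.

Substitute $au$ for $a$ in (4.1), take the convex combinations, and pass to the limit. For $a\in A$ we obtain
$$f(\operatorname{ctr}(za^*a))+g(zaa^*)\le(\psi_+-\psi_-)(a^*xa).$$
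Put $k(a)=f(\operatorname{ctr}(za))+g(za)$. Since $\operatorname{ctr}$ is tracial,
$$k(aa^*)\le(\psi_+-\psi_-)(a^*xa)\qquad(a\in A).\tag{4.2}$$
Moreover, $k(1)=f(z)+g(z)>0$.

*Step 3: making the trace extreme.* Let $\mathcal K$ be the set of pairs $(\tau,k)$ of hermitian functionals on $A$ such that $\tau$ is tracial and (4.2) holds for some positive functionals $\psi_\pm$ on $B$ with $(\psi_++\psi_-)|_A=\tau$. This is a convex cone. Its subset
$$\mathcal K_1=\{(\tau,k)\in\mathcal K:\|\tau\|+\|k\|\le1\}$$
is weak\* compact, because $\|\psi_\pm\|\le\tau(1)$. By Step 2 and the Krein–Milman theorem, $\mathcal K_1$ has an extreme point $(\tau,k)$ with $k(1)>0$. Since $k(1)\le\|x\|\tau(1)$, we have $\tau\neq0$.

Let $q$ be a central projection of $A^{**}$. Inequality (4.2) extends to $a\in A^{**}$. Substituting $aq$ shows that $(q\tau,qk)\in\mathcal K$, with witnesses $y\mapsto\psi_\pm(qyq)$. In the decomposition
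$$(\tau,k)=(q\tau,qk)+((1-q)\tau,(1-q)k),$$
the norms add. By extremality, one of the two summands is therefore zero.

Apply this to the support $q$ of $\tau$, which is central, and to its central subprojections. It follows that $k=qk$ and that $qA^{**}$ is a factor. Rescale $\tau$, $k$ and their witnesses $\psi_\pm$ so that $\tau(1)=1$. Then $\tau$ is an extreme tracial state, and $k$ is a normal functional on $Q=\pi_\tau(A)''\cong qA^{**}$.

*Step 4: a $\pi_\tau$-expectation detects $x$.* Write $\hat a$ for the vector of $H=L^2(A,\tau)$ determined by $a$. Since $\psi_\pm|_A\le\tau$, the formula
$$\langle\Phi_\pm(y)\hat a,\hat b\rangle=\psi_\pm(b^*ya)\qquad(a,b\in A,\ y\in B)\tag{4.3}$$
defines completely positive $A$-bimodule maps $\Phi_\pm:B\to B(H)$. Put $T=\Phi_+(x)-\Phi_-(x)$. By (4.2), normality of $k$ and Kaplansky's theorem,
$$\langle T\hat a,\hat a\rangle\ge k(aa^*)\qquad(a\in Q).$$

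Choose $0<\delta<k(1)$, and let $p\in Q$ be the support of the positive part of $k-\delta\tau$. Then $p\ne0$, and $k\ge\delta\tau$ on $pQp$. For $a\in Q$,
$$\langle Tp\hat a,p\hat a\rangle\ge k(paa^*p)\ge\delta\tau(paa^*p)=\delta\|p\hat a\|^2.$$
Thus $pTp\ge\delta p$. Applying $P$ gives $pP(T)p\ge\delta p$, so $P(T)\ne0$.

By Lemma 3.2(b), however, the maps $P\Phi_\pm$ are multiples of $\pi_\tau$-expectations. They vanish on $X_0$, so $P(T)=0$. This contradiction proves sufficiency.

**Necessity.** Let $\Phi:X\to I(Q)$ be a nonzero bounded bimodule map. Choose $x\in X$ with $\operatorname{Re}\Phi(x)\not\le0$. Lemma 3.2(a) gives $c_1,\dots,c_n\in Q$ and $\delta>0$ with
$$\operatorname{Re}\sum_ic_i^*\Phi(x)c_i\ge\delta.$$

If $Q=A/M$, lift the $c_i$ to $a_i\in A$ and put $x'=\sum a_i^*xa_i$. Then $\operatorname{Re}\Phi\ge\delta$ on $C_A(x')$, so $0\notin C_A(x')$.

If $Q=\pi_\tau(A)''$, then for every $u\in U(A)$,
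$$\operatorname{Re}\sum_i\langle j\Phi(x)c_i\hat u,c_i\hat u\rangle\ge\delta.$$
For $a_i\in A$, the norm $\|(c_i-\pi(a_i))\hat u\|=\|c_i-\pi(a_i)\|_2$ does not depend on $u$. Choose the $a_i$ so that these norms are sufficiently small, and put $x'=\sum a_i^*xa_i$. Then $\operatorname{Re}\langle j\Phi(u^*x'u)\hat1,\hat1\rangle\ge\delta/2$ for all $u\in U(A)$. Again $0\notin C_A(x')$. ∎

## 5. Inclusions

**Theorem 5.1.** *Let $A\subseteq Y\subseteq B$, where $Y$ is a closed self-adjoint $A$-sub-bimodule. The following are equivalent.*

1. *$\operatorname{dist}(C_A(x),Y)=0$ for all $x\in B$.*
2. *For every test $\pi$, any two $\pi$-expectations that agree on $Y$ are equal.*

*Proof.* Condition (1) says that $B/Y$ is averageable. By Theorem 4.1, this means that for every test, no nonzero completely bounded bimodule map $\Phi:B\to I(Q)$ vanishes on $Y$. Taking differences shows that this implies (2).

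Conversely, suppose that such a $\Phi$ exists. Since $Y=Y^*$, we may assume that $\Phi$ is hermitian. By Lemma 3.2(c), it is then a real linear combination of $\pi$-expectations. So $\Phi=s\Psi_1-t\Psi_2$ with $s,t\ge0$ and $\pi$-expectations $\Psi_1,\Psi_2$. From $\Phi(1)=0$ we get $s=t$. Hence $\Psi_1$ and $\Psi_2$ are distinct and agree on $Y$. ∎

We need one standard observation.

**(∗)** *Let $C$ be a closed subspace of $A'\cap B$. If $\operatorname{dist}(C_A(x),C)=0$ for all $x\in B$, then $C_A(x)\cap C\neq\emptyset$ for all $x\in B$.*

Indeed, put $x_0=x$, and choose $x_n\in C_A(x_{n-1})$ and $c_n\in C$ with $\|x_n-c_n\|\le2^{-n}$. Mixing maps fix $c_n$, so $\|x_m-c_n\|\le2^{-n}$ for $m\ge n$. Thus $(x_n)$ converges to a point of $C_A(x)\cap C$.

**Proof of Theorem A.** The equivalence is Theorem 5.1 with $Y=A$. The relative Dixmier property clearly implies (1) and the Dixmier property of $A$. Conversely, these two conditions allow us to average any $x$ first close to $A$, and then close to $\mathbb C$. Apply (∗). ∎

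**Corollary 5.2.** *Suppose that $C_A(a)$ meets the centre of $A$ for every $a\in A$, as it does when $A$ is a von Neumann algebra. Then $C_A(x)\cap(A'\cap B)\ne\emptyset$ for all $x\in B$ if and only if, for every test $\pi$, the $\pi$-expectations are determined by their restrictions to $A'\cap B$.*

*Proof.* Let $Y$ be the closed span of $A\cdot(A'\cap B)$. Two $\pi$-expectations agree on $Y$ exactly when they agree on $A'\cap B$. A finite sum $\sum a_ic_i$, with $a_i\in A$ and $c_i\in A'\cap B$, can be averaged close to $A'\cap B$ by averaging the $a_i$ successively towards the centre. Now use Theorem 5.1 and (∗). ∎

**Proof of Theorem B.** By [HZ], $A$ has the Dixmier property exactly when it has at most one tracial state. If it has none, the only test is $\mathrm{id}_A$, and Theorem A gives case (1).

Suppose that $\tau$ is the unique tracial state, and put $N=\pi_\tau(A)''$. The tests are $\mathrm{id}_A$ and $\pi_\tau$. Extend $\pi_\tau$ to a ucp map $I(A)\to I(N)$. This map is one-to-one by essentiality, so it carries distinct pseudo-expectations to distinct $\pi_\tau$-expectations. Uniqueness for $\pi_\tau$ therefore implies uniqueness for $\mathrm{id}_A$, and Theorem A gives case (2).

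Finally, suppose that $I(N)=N$. We claim that $\Psi\mapsto\tau\circ\Psi$ is a bijection from $\pi_\tau$-expectations to $A$-central states. It is one-to-one because $\tau(\Psi(x)\pi_\tau(a))=\tau(\Psi(xa))$. An $A$-central state $\psi$ restricts to $\tau$ on $A$, so formula (4.3) defines a ucp extension $\Phi:B\to B(L^2(A,\tau))$ of $\pi_\tau$. By centrality, $\Phi(B)$ commutes with the right action of $A$. Hence $\Phi(B)\subseteq N$, and $\tau\circ\Phi=\psi$. ∎

**Remark 5.3.** Without injectivity, uniqueness of the central state is neither necessary nor sufficient.

* By Theorem B and rigidity, $N\subseteq I(N)$ has the relative Dixmier property for every II$_1$ factor $N$. If $N$ is not injective, there is no $N$-central state, since one would give a conditional expectation onto $N$ as above.
* For $A=C_r^*(\mathbb F_2)$, the diagonal inclusion $A\subseteq A\oplus B(\ell^2\mathbb F_2)$ has exactly one $A$-central state, by nonamenability. The central projection $(1,0)$ cannot be averaged to a scalar.

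## 6. Automorphisms

**Proof of Theorem C.** The implication (1)⇒(2) is [R1, Theorem 2.18(i)], which does not assume separability. The implication (2)⇒(3) is immediate, since for invariant $\tau$ the algebra $\pi_\tau(A)''$ is an invariant central summand of the finite part of $A^{**}$.

Suppose that (1) fails. Let $w\in A\rtimes_\alpha\mathbb Z$ be the unitary implementing $\alpha$. Since $v(bw)v^*=vb\alpha(v)^*w$, the bimodule $Aw$ is not averageable. Theorem 4.1 gives a test $\pi:A\to Q$ and a nonzero bimodule map $\Phi:Aw\to I(Q)$. The element $y=\Phi(w)$ is nonzero, and
$$y\pi(a)=\pi(\alpha(a))y\qquad(a\in A).$$
By Lemma 3.2(b), $y^*y$ and $yy^*$ are scalars. We may therefore assume that $y$ is unitary.

We first check that the test is invariant and that $y$ implements the induced automorphism $\beta$ of $Q$. For $Q=A/M$ this is immediate from the displayed relation.

In the tracial case, $j(y)$ is a nonzero intertwiner between the factor representations $\pi$ and $\pi\alpha$. They are thus quasi-equivalent, so there is $\beta\in\operatorname{Aut}(Q)$ with $\beta\pi=\pi\alpha$. Uniqueness of the trace on $Q$ gives $\tau\alpha=\tau$. By normality, $j(y)c=\beta(c)j(y)$ for all $c\in Q$. Applying $P$ gives $yc=\beta(c)y$.

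It remains to show that $\beta$ is inner. This follows from a theorem of Saitô and Wright [SW], but there is a short direct argument. Multiply $y$ by a scalar of modulus one so that $\operatorname{Re}y\not\le0$. Lemma 3.2(a) gives $c_i\in Q$ and $\delta>0$ with
$$\operatorname{Re}(by)\ge\delta,\qquad\text{where }b=\sum_ic_i^*\beta(c_i)\in Q.$$
Hence $b$ is invertible. Write $b=|b^*|v$ with $v\in U(Q)$.

For $\lambda\in\operatorname{sp}(vy)$, choose a state $\omega$ on $I(Q)$ with $\omega(vy)=\lambda$. The unitary $vy$ lies in the multiplicative domain of $\omega$, so
$$\delta\le\operatorname{Re}\omega(|b^*|vy)=\omega(|b^*|)\operatorname{Re}\lambda.$$
Thus $t=\min\{\operatorname{Re}\lambda:\lambda\in\operatorname{sp}(vy)\}$ is positive, and
$$\|\operatorname{Ad}v\circ\beta-\mathrm{id}_Q\|\le2\|vy-t\|\le2\sqrt{1-t^2}<2.$$
By [KR, Theorem 7], $\operatorname{Ad}v\circ\beta$ is the exponential of a bounded \*-derivation of $Q$. Derivations of simple unital C\*-algebras are inner [Sa]. So $\beta$ is inner, and (3) fails. ∎

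## 7. Four counterexamples

### 7.1. Unitaries do not detect the strong averaging property

An automorphism $\alpha$ has the *averaging property* if $0\in\overline{\operatorname{conv}}\{v\alpha(v)^*:v\in U(A)\}$. Question 2.5 of [R1] asks whether $\alpha$ has the strong averaging property whenever every $\operatorname{Ad}u\circ\alpha$ has the averaging property. The answer is no.

Let $\beta$ be the shift on $D=\mathcal O_\infty^{\otimes\mathbb Z}\cong\mathcal O_\infty$. Its nonzero powers are outer, so $Q=D\rtimes_\beta\mathbb Z$ is simple [Ki]. Let $w\in Q$ implement $\beta$, and put
$$A=\{f\in C([0,1],Q):f(0)\in D\}\subseteq B=C([0,1],Q),\qquad\alpha=\operatorname{Ad}w|_A.$$
The automorphism $\alpha$ is inner on the fibre at $1$, so it does not have the strong averaging property.

Fix $u\in U(A)$. The averaging property for $\operatorname{Ad}u\circ\alpha$ is equivalent to $0\in C_A(uw)$. Since $A$ has no tracial state, Lemma 4.2 reduces this to finding, for each $\varepsilon>0$, a unital $A$-inner map $\theta$ with $\|\theta(uw)\|<\varepsilon$. We first do this in each fibre.

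At $t=0$, apply Theorem C to $\beta$. This gives a map with coefficients in $D$.

For $t>0$, the unitary $v=u(t)w$ has the same $K_1$-class as $w$, since $K_1(D)=0$. This class is nonzero, because the Pimsner–Voiculescu boundary map sends it to $\pm[1]\in K_0(D)=\mathbb Z$. So $\operatorname{sp}(v)=\mathbb T$. Choose nonzero continuous functions $g_\pm\ge0$ on $\mathbb T$, supported within distance $\varepsilon/2$ of $\pm1$. By simplicity, there are finitely many $c_{\pm,i}\in Q$ with $\sum_ic_{\pm,i}^*g_\pm(v)^2c_{\pm,i}=1$ for each sign. The coefficients $2^{-1/2}g_\pm(v)c_{\pm,i}$ define a unital inner map that sends $v$ to an element of norm at most $\varepsilon/2$.

Each fibrewise estimate persists on a neighbourhood of $t$, which we choose to avoid $0$ when $t>0$. Take a finite partition of unity $(f_l)$ subordinate to these neighbourhoods. Multiplying the corresponding coefficients by $f_l^{1/2}$ gives elements of $A$, and these define the required $\theta$.

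### 7.2. The Galois correspondence fails over non-normal subgroups

Suppose that $\Gamma$ acts on $A$ with the strong averaging property, and that a subgroup $\Lambda$ acts minimally. Question 3.6 of [R1] asks whether every C\*-algebra between $A\rtimes_r\Lambda$ and $A\rtimes_r\Gamma$ comes from an intermediate subgroup. The answer is no.

Let $\Gamma$ be free on $s,t$, let $\Lambda=\langle s\rangle$, and let $A=C(\mathbb T)\otimes\mathcal O_\infty^{\otimes\Gamma}$. Use the Bernoulli action on the second factor. On $\mathbb T$, let $s$ act by an irrational rotation and $t$ trivially. Then $\Lambda$ acts minimally, and the action of $\Gamma$ has the strong averaging property by Theorem C.

Take a proper nonzero ideal $J\subset A$, and put $\mathcal D=C^*(A,u_s,Ju_t)$. A product of elements of $A$, $\{u_s^{\pm1}\}$, $Ju_t$ and $u_t^*J$ traces a path from $e$ in the Cayley tree. If the path ends at $t$, it traverses the edge from $e$ to $t$, so the product lies in $A(Ju_t)A=Ju_t$. Hence the $t$-th Fourier coefficient maps $\mathcal D$ onto $J$. For a crossed product by a subgroup, this image is $0$ or $A$.

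### 7.3. A faithful unique pseudo-expectation without aperiodicity

Aperiodicity of $A\subseteq B$ requires, in particular, that for each $x\in B$,
$$\inf\{\operatorname{dist}(hxh,A):h\in A_+,\ \|h\|=1\}=0.$$
Kwaśniewski and Meyer proved that aperiodicity implies uniqueness of the pseudo-expectation, and asked about the converse ([KM, Remark 7.5]; see [Za]). We give a counterexample with the relative Dixmier property. It also shows that compressions $hxh$, on which the proofs in [R1] rest, do not suffice for Theorem A.

Put $A_1=\mathbb C$, $C_1=M_2$ and $x=\operatorname{diag}(1,-1)\in C_1$. Given $A_n=M_d$ and $C_n=M_m$, let $k=dm^2$ and define $\iota:C_n\to M_k$ by $\iota(c)=c\otimes1_{dm}$. Choose a finite $2^{-n-2}$-dense set $F\subset U(k)$. Put $A_{n+1}=A_n\otimes M_k$ and $C_{n+1}=B(\ell^2F)$. Embed $B_n=A_n\otimes C_n$ in $B_{n+1}$ by
$$a\otimes c\mapsto\sum_{u\in F}a\otimes u^*\iota(c)u\otimes e_{uu}.$$

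The limit is an inclusion $A\subseteq B$ of UHF algebras. Averaging $b\in B_n$ over $U(A_{n+1})$ gives $\operatorname{tr}(b)1$. Hence $\operatorname{tr}(b)1\in C_A(b)$ for all $b\in B$. By Theorem A, the pseudo-expectation $\Psi$ is unique. It is faithful, because $\Psi(b)=0$ forces $\operatorname{tr}(b)=0$.

We claim that every state of $A_n$ has extensions $\omega_\pm$ to $B_n$ with $\pm\omega_\pm(x)\ge\frac12+2^{-n}$. This is clear for $n=1$. For the inductive step, by convexity it suffices to treat a vector state of $A_{n+1}$, given by $\xi\in\mathbb C^d\otimes\mathbb C^k$.

Extend its restriction to $A_n$ to a state $\omega_+$ on $B_n$ as in the claim. Write $\omega_+=\langle(\mathrm{id}\otimes\iota)(\cdot)\eta,\eta\rangle$ for a unit vector $\eta\in\mathbb C^d\otimes\mathbb C^m\otimes\mathbb C^{dm}$. The vectors $\xi$ and $\eta$ induce the same state on $M_d$, so $\eta=(1\otimes v)\xi$ for some $v\in U(k)$. Choose $u\in F$ within $2^{-n-2}$ of $v$. The vector state of $\xi\otimes\delta_u$ extends the given state, and its value at $x$ is at least $\omega_+(x)-2^{-n-1}$. The other sign is treated in the same way, which proves the claim.

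By weak\* compactness, every state $\omega$ of $A$ has extensions $\omega_\pm$ to $B$ with $\pm\omega_\pm(x)\ge\frac12$. Given $h\in A_+$ of norm one, choose $\omega$ with $\omega(h)=1$. For every $a\in A$,
$$2\|hxh-a\|\ge(\omega_+-\omega_-)(hxh-a)=(\omega_+-\omega_-)(x)\ge1.$$
So the inclusion is not aperiodic.

### 7.4. A faithful unique pseudo-expectation without norming

The algebra $A$ *norms* $B$ if $\|X\|=\sup\|RXC\|$ for all $n$ and all $X\in M_n(B)$, where $R$ and $C$ range over row and column contractions with entries in $A$. Free groups were used to obstruct norming in [PSS].

Let $G=\mathbb F_2*\mathbb F(g_1,g_2,\dots)$, and put $A=C_r^*(\mathbb F_2)\subseteq B=C_r^*(G)$. Given finitely many nontrivial elements of $G$, choose $h\in\mathbb F_2$ commuting with none of them. For each such element $g$, the conjugates $h^lgh^{-l}$ are free generators of a subgroup. By [AO],
$$\Big\|\frac1n\sum_{l=1}^n\lambda(h^lgh^{-l})\Big\|\le\frac2{\sqrt n}.$$
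So the inclusion has the relative Dixmier property. Since $A$ is simple, Theorem A shows that the canonical faithful conditional expectation is the only pseudo-expectation.

Let $E_j^\pm$ be the projection onto the span of the reduced words beginning with $g_j^{\pm1}$, and let $\tau$ be the canonical trace. Then
$$\lambda(g_j)=E_j^+\lambda(g_j)+\lambda(g_j)E_j^-,\qquad E_i^-cE_j^-=\delta_{ij}\tau(c)E_j^-\quad(c\in A).$$
For a column contraction $(c_j)$ over $A$, these identities give
$$\Big\|\sum_j\lambda(g_j)c_j\Big\|\le\Big\|\sum_jc_j^*c_j\Big\|^{1/2}+\Big(\sum_j\tau(c_jc_j^*)\Big)^{1/2}\le2.$$
The matrix $X=[\lambda(g_i^{-1}g_j)]_{i,j\le n}$ therefore satisfies $\|RXC\|\le4$ for all $R$ and $C$, while $\|X\|=n$. So $A$ does not norm $B$.
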